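\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ab}{\mathcal A}
\newcommand{\Cas}{\mathcal C}
\newcommand{\Lb}{\bar L}
\newcommand{\hb}{\bar h}
\newcommand{\rb}{\bar\rho}
\newcommand{\tm}{\tau_{\min}}

\begin{document}

\title[The twist spectrum]{On the twist spectrum of unitary conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

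\begin{abstract}
We prove that twist is additive at large spin in every unitary conformal field theory in dimension $d\ge3$. Given two non-free primaries of twists $\tau_1,\tau_2$, in arbitrary representations of the rotation group, each value $\tau_1+\tau_2+2n\ne d$ is approached, at a power rate, by primaries of every sufficiently large admissible spin. Their multiplicities are at least those of generalized free fields. We deduce the existence of multi-twist operators with any number of constituents. Finally, we prove the formula predicted by the lightcone bootstrap for the mean anomalous dimension of the leading double-twist family of a scalar field. Only four-point functions are used.
\end{abstract}

\maketitle

\section{Introduction}
The central claim of the lightcone bootstrap is that twists add at large spin. It was derived heuristically by Fitzpatrick, Kaplan, Poland and Simmons-Duffin \cite{FKPS} and by Komargodski and Zhiboedov \cite{KZ}, following \cite{Pa}, \cite{CG}, \cite{AM}. We prove it for arbitrary operators, in the following form.

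\begin{theorem}\label{T1}
Let $O_1,O_2$ be primaries of a unitary conformal field theory in dimension $d\ge3$, with spins $\ell_1,\ell_2$ and twists $\tau_1,\tau_2$. Let $\tau=\tau_1+\tau_2+2n$, where $n\in\Z_{\ge0}$, and $n=0$ if $O_1$ or $O_2$ is free. Assume that $\tau\ne d$, and let $0<\sigma<\tm/2$. Then for every sufficiently large $\ell\in\ell_1+\ell_2+\Z$ (even, if $O_1=O_2$) the operator product expansion of $O_1$ and $O_2$ contains a primary of spin $\ell$ whose twist differs from $\tau$ by at most $\ell^{-\sigma}$.
\end{theorem}

Recall that a primary has a dimension $\Delta$ and a highest weight with respect to $so(d)$. Its \emph{spin} $\ell$ is the first entry of this weight, and its \emph{twist} is $\Delta-\ell$. We do not count the identity among the primaries. By unitarity the twist is at least $\frac{d-2}2$, and the primary is called \emph{free} if equality holds. We denote by $\tm$ the infimum of all twists. The axioms we use are the usual ones for Euclidean four-point functions (Definition \ref{def:cft}).

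Theorem \ref{T1} is a consequence of Theorem \ref{thm:main}, which also controls multiplicities, transverse spins and operator product coefficients. The value $\tau=d$ is allowed there, unless the twists of primaries of large spin accumulate at the unitarity bound $d-2$ from above.

For $O_1=O_2=\phi$ a real scalar, Pal, Qiao and Rychkov \cite{PQR} proved that the twist $2\Delta_\phi$ is approached along some sequence of spins. For the same four-point function, van Rees \cite{vR} proved that the spectrum and the coefficients at large spin and fixed twist tend to those of a generalized free field. These theorems cannot be iterated, because the operators which they produce are not scalars. To our knowledge, additivity for operators with spin, and with it the existence of triple-twist operators, has remained open. Iterating Theorem \ref{thm:main} we obtain

\begin{theorem}\label{T2}
Let $O_1,\dots,O_k$, $k\ge3$, be non-free primaries, not necessarily distinct, with spins $\ell_i$ and twists $\tau_i$. Let $\tau=\tau_1+\dots+\tau_k+2n\ne d$, $n\in\Z_{\ge0}$, and let $\epsilon>0$. Then the number of primaries of spin $\ell$ with twist in $(\tau-\epsilon,\tau+\epsilon)$ tends to infinity as $\ell\to\infty$ in $\ell_1+\dots+\ell_k+\Z$.
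\end{theorem}

Our last result is the formula of \cite{FKPS}, \cite{KZ} for the first correction to the twist. It holds at each large even spin, for a weighted mean which is defined precisely in Section \ref{sec:corr}.

\begin{theorem}\label{T3}
Let $\phi$ be a real scalar primary of dimension $\Delta$ and norm $1$, and let $\tau_*$ be the infimum of the twists of the primaries in $\phi\times\phi$. Assume that, for some $\eta>0$, only finitely many of them have twist less than $\tau_*+\eta$. Let $\ell_i,\lambda_i$ be the spins and the coefficients of those of twist $\tau_*$. Then, as $\ell\to\infty$ through even values, the mean twist of the leading double-twist family is
\[
2\Delta-\frac{2\,\Gamma(\Delta)^2}{\Gamma(\Delta-\tau_*/2)^2}\,\frac{\Lambda}{\ell^{\tau_*}}+o(\ell^{-\tau_*}),
\qquad \Lambda=\sum_i|\lambda_i|^2\frac{\Gamma(\tau_*+2\ell_i)}{\Gamma(\tau_*/2+\ell_i)^2}.
\]
\end{theorem}

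The starting point is an idea of Kac, M\"oseneder Frajria and Papi \cite[Lemma 3.1]{KMP}. If $a$ is a quasiprimary vector of a vertex algebra and $m$ lies in a unitary module, then $\|a_{-n}m\|^2$ is eventually a polynomial in $n$, whose top coefficient comes from the vacuum term of the operator product and is proportional to $(a,a)\|m\|^2$. Thus a very high mode acts on $m$ as if it created a separate tensor factor. In \cite{KMP} this transfers positivity from a module to the vacuum. We apply it to modes of large angular momentum, and obtain an asymptotically isometric map from a tensor product to the state space (Lemma \ref{lem:key}).

There are two new difficulties. First, the norms are not polynomials, and we need them on primaries of one given spin. We extract them by an Abel transform (cf.\ \cite{Ko}) and singularity analysis \cite{FO}, in the radial coordinate of \cite{PRER}, \cite{HR}. Here we borrow the use of powers of the Casimir operator from the physics literature (see \cite{SD}), the test function $\sin^2$ from \cite{CH}, and the use of analytic continuation in the variable conjugate to the twist from \cite{vR}. Second, the vectors so obtained might be descendants. We exclude this by a contraction of the conformal algebra (Lemma \ref{lem:gap}), so that no conformal blocks in dimension $d$ are needed.

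Section 2 collects the background. Section 3 contains the asymptotic estimate, and Sections 4, 5 and 6 prove Theorems \ref{T1}, \ref{T2} and \ref{T3} respectively.

\section{Notation and background}
\subsection{The conformal algebra}\label{sub:alg}
Let $\g=so(d+2,\C)$, with dilation $D$, and let $J$ be the rotation in the plane of the coordinate $z=x^1+ix^2$. The conformal maps of this plane give two commuting copies of $sl_2$, with the usual bases $L_k$, $\Lb_k$ $(k=0,\pm1)$, where
\[
L_0=\tfrac12(D+J),\qquad \Lb_0=\tfrac12(D-J).
\]
For a weight vector $a$ we write $h_a,\hb_a,J_a$ for the eigenvalues of $L_0,\Lb_0,J$. For $3\le i\le d$ let $P_i$ be the translations, $K_i=P_i^\dagger$ and $E_i=[K_i,L_{-1}]$. We normalize them so that
\begin{equation}\label{rel}
[K_i,P_i]=D,\quad [E_i,E_i^\dagger]=J,\quad [E_i,P_j]=\delta_{ij}L_{-1},\quad [L_1,E_i]=K_i,\quad [L_1,P_i]=E_i^\dagger .
\end{equation}
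The \emph{raising operators} $L_{-1},\Lb_{-1},P_i,E_i^\dagger$ change $(h,\hb)$ by $(1,0)$, $(0,1)$, $(\frac12,\frac12)$, $(-\frac12,\frac12)$. Together with their adjoints, $D$, $J$ and the transverse rotations $so(d-2)$, they span $\g$.

A weight vector is a \emph{collinear primary} if it is killed by $L_1$, and a \emph{top vector} if it is killed by $L_1,\Lb_1,K_i,E_i$. In a unitary module we denote by $\pi$ the orthogonal projection onto $\ker L_1$; its kernel is the image of $L_{-1}$. Scalar products are conjugate linear in the first argument.

Let $M$ be a non-trivial irreducible unitary lowest weight module, of spin $\ell$ and twist $\tau$. Its top vectors form an irreducible $so(d-2)$-module $T$, on which $J=\ell$ and $2\Lb_0=\tau$. The ordered monomials in the raising operators, applied to $T$, span $M$. In particular, the collinear primaries with bounded $\hb$ span a finite-dimensional space, on which $J-\ell$ is bounded in terms of the bound for $\hb$. We use the following facts \cite{EHW}, \cite{Do}.
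\begin{itemize}
\item[(U1)] One has $\tau\ge\frac{d-2}2$, and $h,\hb\ge\tau/2$ on $M$.
\item[(U2)] Let $\ell$ be large, for a given $T$. Then $\tau\ge d-2$. If $\tau>d-2$, then $M$ is a generalized Verma module, and we call it \emph{long}. If $\tau=d-2$, then $M$ is the quotient of a generalized Verma module by a long module of spin $\ell-1$, twist $d$ and top $T$.
\end{itemize}
In a long module the ordered monomials of a fixed bidegree, applied to a basis of $T$, are linearly independent once $\ell$ is large.

\subsection{Conformal field theories}
We need only the part of the Euclidean axioms which concerns four points (cf.\ \cite{KQR}).

\begin{definition}\label{def:cft}
A \emph{unitary conformal field theory} in dimension $d$ has the following data and properties.
\begin{enumerate}
\item The state space $V=\C\one\oplus V_+$ is an orthogonal sum of the trivial $\g$-module and of non-trivial irreducible unitary lowest weight modules, called the \emph{primaries}. Finitely many of them have dimension below any given bound. The vectors of half-integer spin are odd.
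\item For $a_1,\dots,a_4\in V$ there is a real analytic function $\langle a_1(x_1)\cdots a_4(x_4)\rangle$ of distinct points of $\R^d$. It is multilinear, conformally covariant, and symmetric under permutations with the usual sign rule.
\item For $a,b\in V$ and distinct $x_1,x_2$ in the open unit ball there is a vector $a(x_1)b(x_2)\one$ in the Hilbert completion of $V$, bilinear in $a,b$. The scalar product of two such vectors is the four-point function in which the first pair of fields is conjugated and reflected in the unit sphere. The component along $\one$ is the two-point function determined by the scalar product of $V$.
\item On the components of these vectors, translations of $a$ and $b$ act as derivatives, and for $X\in\g$, $X_x=e^{-x\cdot P}Xe^{x\cdot P}$,
\begin{equation}\label{cov}
X\,a(x_1)b(x_2)\one=(X_{x_1}a)(x_1)b(x_2)\one+a(x_1)(X_{x_2}b)(x_2)\one .
\end{equation}
\end{enumerate}
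\end{definition}

From now on all points lie in the $z$-plane. For weight vectors $a,b$ define a formal sum $\psi(a,b)$ of weight vectors of $V$ by
\[
a(\rho)b(-\rho)\one=\rho^{L_0-h_a-h_b}\rb^{\,\Lb_0-\hb_a-\hb_b}\psi(a,b),\qquad 0<|\rho|<1 .
\]
Thus $\|r^D\psi(a,b)\|<\infty$ for $r<1$. Permutation symmetry, and \eqref{cov} for $L_{-1}$ and $L_0$, give
\begin{gather}
\psi(b,a)=\pm(-1)^{J-J_a-J_b}\psi(a,b),\label{exch}\\
\pi\psi(L_{-1}a,b)=-\pi\psi(a,L_{-1}b)=\tfrac12(L_0-h_a-h_b)\,\pi\psi(a,b),\label{der}
\end{gather}
where the minus sign in \eqref{exch} occurs when $a$ and $b$ are both odd.

We compare $V$ with the graded symmetric square $S^2V_+$, with the scalar product $(a'b',ab)=(a',a)(b',b)\pm(a',b)(b',a)$. This is the two-particle space of generalized free fields. For $a,b\in V_+$ the analogue of $\psi(a,b)$ is
\[
\psi^0(a,b)=\bigl(e^{L_{-1}+\Lb_{-1}}a\bigr)\bigl(e^{-L_{-1}-\Lb_{-1}}b\bigr).
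\]
It satisfies \eqref{cov}--\eqref{der} as well. A superscript $0$ always refers to this model.

\subsection{Collinear blocks and the Abel transform}
Let $a,b,a',b'\in V_+$ be collinear primaries, and put
\[
\delta=h_a-h_b,\quad \delta'=h_{a'}-h_{b'},\quad \alpha=\tfrac12(\delta+\delta'),\quad\beta=\tfrac12(\delta-\delta'),\quad \Sigma=h_a+h_b+h_{a'}+h_{b'} .
\]
Since $h,\hb\ge0$ on $V$, the Cauchy--Schwarz inequality shows that the series
\begin{equation}\label{F}
F(\rho,\rb)=\bigl(\psi(a',b'),\rho^{L_0}\rb^{\,\Lb_0}\psi(a,b)\bigr)
\end{equation}
converges absolutely for independent $\rho,\rb$ in the universal cover of the punctured unit disc.

Let $c$ run over an orthonormal basis of collinear primaries of $V$, and put $\psi_c=(c,\psi(a,b))$, $\psi'_c=(c,\psi(a',b'))$. Represent a vector $\xi$ of the $sl_2$-module generated by $c$ by the function $(c,e^{yL_1}\xi)$. By \eqref{cov}, the component of $\psi(a,b)$ in this module is $\psi_c\varphi^\delta_h$, where $h=h_c$ and $\varphi_h^\delta(y)=(1-y)^{-h-\delta}(1+y)^{-h+\delta}$. Hence
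\begin{equation}\label{blocks}
F(\rho,\rb)=\sum_c\overline{\psi'_c}\,\psi_c\,f_{h_c}(\rho)\,\rb^{\,\hb_c},\qquad f_h(\rho)=(\varphi_h^{\delta'},\rho^{L_0}\varphi_h^\delta)=\rho^h(1+O(\rho)).
\end{equation}
The term $c=\one$ is a constant, which vanishes unless $\delta=\delta'=0$. The blocks satisfy the Casimir equation $\Cas f_h=h(h-1)f_h$, where
\[
\Cas=(\rho\partial_\rho)^2-\frac{1+\rho^2}{1-\rho^2}\,\rho\partial_\rho-\frac{4\alpha^2\rho}{(1-\rho)^2}+\frac{4\beta^2\rho}{(1+\rho)^2};
\]
this is the usual hypergeometric equation, in the radial coordinate.

Let
\[
\Omega=\{\rho:\ 0<|\rho|<2,\ |\arg(\rho-1)|>\tfrac\pi4,\ |\arg(-\rho-1)|>\tfrac\pi4\}.
\]
For $\rho\in\Omega$ and $\lambda\ge1$ we have $\rho/\lambda\in\Omega$. Set
\[
s=\sqrt{(\lambda-1)(1-\rho^2/\lambda)},\qquad
\kappa=\Bigl(\frac{1-\rho+is}{1-\rho-is}\Bigr)^{\alpha}\Bigl(\frac{1+\rho+is}{1+\rho-is}\Bigr)^{\beta},
\]
with the branches continued from the principal ones for $0<\rho<1$, and define
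\[
\Ab f(\rho)=\frac1{2\pi}\int_1^\infty(\kappa+\kappa^{-1})\,f(\rho/\lambda)\,\partial_\lambda s\;d\lambda .
\]

\begin{lemma}\label{lem:abel}
(1) The kernel of $\Ab$ is holomorphic in $\rho\in\Omega$. If $A>1$ and $|f(\rho)|\le|\rho|\,|1-\rho^2|^{-A}$ along a ray in $\Omega$, then $|\Ab f(\rho)|\le C|1-\rho^2|^{1-A}$ on this ray, with $C$ independent of the ray.

(2) For $h>\frac12$ and $|\rho|<1$,
\[
\Ab f_h=\gamma(h)\rho^h,\qquad \gamma(h)=\frac{2^{1-2h}\,\Gamma(2h-1)}{\Gamma(h+\delta)\Gamma(h-\delta)} .
\]
As $h\to\infty$, $\gamma(h)\sim(4\pi h)^{-1/2}$.
\end{lemma}
\begin{proof}
(1) On $\Omega$ we have $|\lambda\mp\rho|\asymp|1\mp\rho|+\lambda-1$, and the same holds with $\sqrt\lambda$ in place of $\lambda$. It follows that $|s|$ and $|1\mp\rho|$ are $O(|\lambda\mp\rho|/\sqrt\lambda)$. Since
\begin{equation}\label{sq}
(1\mp\rho+is)(1\mp\rho-is)=(\lambda\mp\rho)^2/\lambda ,
\end{equation}
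the two factors on the left do not vanish and have comparable moduli. As $\alpha,\beta$ are real, $\kappa^{\pm1}$ is holomorphic and bounded. Moreover $\partial_\lambda s=(1-\rho^2/\lambda^2)/2s$. Put $\varepsilon=|1-\rho^2|$ and $\mu=\lambda-1$. The range $\lambda\le2$ contributes at most a constant times
\[
\int_0^1(\varepsilon+\mu)^{\frac12-A}\mu^{-\frac12}\,d\mu=O(\varepsilon^{1-A}).
\]
For $\lambda\ge2$ the integrand is $O(\lambda^{-3/2})$.

(2) By analyticity we may take $r=1/\rho>1$ real. The vector $e^{vL_1}\rho^{L_0}\varphi_h^\delta$ is the function $r^h(r-v-y)^{-h-\delta}(r+v+y)^{-h+\delta}$. By Cauchy's beta integral, its integral over $v\in i\R$ with respect to $dv/2\pi i$ is the constant $\gamma(h)\rho^{h-1}$. The convergence is uniform for $y$ in a disc of radius greater than $1$, so we may pair with $\varphi_h^{\delta'}$ under the integral sign.

The function $(\varphi_h^{\delta'},e^{vL_1}\rho^{L_0}\varphi_h^\delta)$ is the four-point block at the points $r-v,\,-r-v,\,1,\,-1$. By M\"obius covariance it equals
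\[
\Bigl(\frac{r-1+v}{r-1-v}\Bigr)^\alpha\Bigl(\frac{r+1+v}{r+1-v}\Bigr)^\beta f_h(\rho'),\qquad
\Bigl(\frac{1-\rho'}{1+\rho'}\Bigr)^2=\frac{(r-1)^2-v^2}{(r+1)^2-v^2}.
\]
Substitute $v=\pm irs$. Then $\rho'=\rho/\lambda$ by \eqref{sq}, and the prefactor is $\kappa^{\pm1}$.
\end{proof}

\subsection{Two facts from complex analysis}
The first is the transfer theorem of \cite{FO}.
\begin{itemize}
\item[(C1)] If $I$ is holomorphic on $\Omega\cap\{|\rho|>\frac12\}$ and $|I(\rho)|\le|1-\rho^2|^{-B}$ there, then its Laurent coefficient of index $\ell\to+\infty$ is $O(\ell^{B-1})$, uniformly in $I$. More generally, if $I=c_\pm(1\mp\rho)^{-B}+O(|1\mp\rho|^{-B+\eta})$ near $\pm1$, with $0<\eta\le1$, this coefficient is $(c_++(-1)^\ell c_-)\ell^{B-1}/\Gamma(B)+O(\ell^{B-1-\eta})$.
\item[(C2)] Let $g_\ell$ be holomorphic and locally uniformly bounded on the half-plane $\Re\zeta<-\log4$, and let $g_\ell=O(\ell^{-B})$, $B>0$, uniformly on compact real intervals. Then for each $B'<B$ there is a real $\zeta_0$ such that $g_\ell=O(\ell^{-B'})$ uniformly on $\zeta_0+i[-2\pi,2\pi]$.
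\end{itemize}
To see (C2), apply the two-constants theorem to the upper and lower half-discs of radius $R$ centred at $\zeta_0=-R-2$. The harmonic measure of the diameter, seen from the segment in question, tends to $1$ as $R\to\infty$.

\section{A product of two fields at large spin}\label{sec:key}
We keep the notation above. The next lemma is the only place in this section where the crossed channels enter.

\begin{lemma}\label{lem:cross}
The function $F-F^0$ continues holomorphically to a neighbourhood of the points with $\rho\in\Omega$, $0<|\rb|<1$ and $\arg\rb=-\arg\rho$. At these points, for $|\rho|\ge\frac14$ and $|\rb|$ in a compact subset of $(0,1)$,
\[
|\partial_\rho^{\,k}(F-F^0)|\le C_k\,|1-\rho^2|^{\tm-\Sigma-k}\qquad(k\ge0).
\]
\end{lemma}
\begin{proof}
Assume first that the four vectors are also killed by $\Lb_1$. When $\rb$ is the conjugate of $\rho$, the function $F$ is a monomial times the four-point function with $a,b$ at $\rho,-\rho$ and the conjugates of $a',b'$ at $1,-1$. Put
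\[
\rho_t=\Bigl(\frac{1-\sqrt\rho}{1+\sqrt\rho}\Bigr)^2,\qquad m(z)=\sqrt{\rho_t}\;\frac{z-\sqrt\rho}{z+\sqrt\rho}.
\]
The map $m$ sends $1,\rho,-1,-\rho$ to $\rho_t,-\rho_t,1,-1$. As $\rho\to1$, its derivative has order $1-\rho$ at the first two points and $(1-\rho)^{-1}$ at the other two. Covariance and permutation symmetry therefore give
\begin{equation}\label{crossing}
F(\rho,\rb)=(1-\rho)^{-\Sigma}\,u(\rho)\,\tilde u(\rb)\,F^t(\rho_t,\rb_t).
\end{equation}
Here $F^t$ is a series of the form \eqref{F} in which $a$ is paired with the conjugate of $a'$, the function $u$ is holomorphic off $(-\infty,0]$, and $\tilde u$ is holomorphic in the unit disc off $(-1,0]$. By analytic continuation \eqref{crossing} holds for independent $\rho,\rb$. Since $|\rho_t|<1$ whenever $|\arg\rho|<\pi$, it continues $F$ across the unit circle, with a cut along $[1,\infty)$.

The vacuum term of $F^t$ gives a product of two-point functions, which is one of the two terms of $F^0$. All the other terms of $F^t$ have $h\ge\tm/2$ by (U1). Their sum is thus $O(|\rho_t|^{\tm/2})=O(|1-\rho|^{\tm})$, as long as $|\rho_t|,|\rb_t|$ stay away from $1$. The second term of $F^0$ is regular for $|\arg\rho|<\pi$, and $\Sigma>\tm$. This proves the bound for $k=0$ and $|\arg\rho|,|\arg\rb|\le\frac{3\pi}4$, on the whole cut region $\frac18\le|\rho|\le3$. By \eqref{exch}, exchanging $a$ and $b$ gives the same bound around the negative axis. The bounds for $k>0$ follow from Cauchy's estimates on discs of radius proportional to $|1-\rho^2|$.

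A general collinear primary is a sum of vectors $\Lb_{-1}^{\,j}a$ with $L_1a=\Lb_1a=0$. By covariance, passing to such vectors amounts to applying to $F$ and $F^0$ the same differential operator in $\rb$, with coefficients holomorphic for $0<|\rb|<1$. Cauchy's estimates in $\rb$ finish the proof.
\end{proof}

Fix a large integer $N$, put $w(h)=(h(h-1))^N\gamma(h)$, and define complex measures on $[0,\infty)$ by
\[
\nu_\ell=\ell^{\,2-2N-\Sigma}\sum_{c:\,J_c=\ell}w(h_c)\,\overline{\psi'_c}\,\psi_c\;\delta_{\hb_c},
\]
where $\delta_t$ is the unit mass at $t$. Define $\nu_\ell^0$ in the same way.

\begin{proposition}\label{prop:laplace}
As $\ell\to\infty$, the integrals $\int4^{-t}d|\nu_\ell|$ and $\int4^{-t}d|\nu^0_\ell|$ are bounded, and
\[
\int q^t\,d(\nu_\ell-\nu_\ell^0)(t)=O(\ell^{-\tm})
\]
uniformly for $q$ in compact subsets of $(0,\frac14]$.
\end{proposition}
\begin{proof}
Let $R$ be obtained from $\Cas^N(F-F^0)$ by deleting, in the expansions \eqref{blocks}, the terms with $h_c\le1$. The operator $\Cas$ has regular singularities at $\pm1$. Hence the blocks with $\tm/2\le h\le1$ continue to $\Omega$ and are $O(|1-\rho^2|^{-B})$, uniformly in $h$, for some $B$. The sum of the moduli of their coefficients converges. So the deleted part obeys the same bound, with $B$ independent of $N$.

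Choose $N$ so that $A=\Sigma-\tm+2N$ exceeds $B$ and $2$. By Lemma \ref{lem:cross},
\[
|R(\rho,\rb)|\le C|\rho|\,|1-\rho^2|^{-A}
\]
at the points considered there. This includes small $\rho$, since only powers $\rho^h$ with $h>1$ remain.

Apply $\Ab$ in the first variable and put $I(\rho)=(\Ab R)(\rho,q/\rho)$. For $\frac12<|\rho|<1$ we may integrate term by term. Lemma \ref{lem:abel}(2) and the identity $\rho^h(q/\rho)^{\hb}=q^{\hb}\rho^{h-\hb}$ show that $I$ is a Laurent series, possibly multiplied by $\rho^{1/2}$. For $\ell>1$ the coefficient of $\rho^\ell$ is
\[
\ell^{\,2N+\Sigma-2}\int q^t\,d(\nu_\ell-\nu^0_\ell).
\]
By Lemma \ref{lem:abel}(1), $I$ continues to $\Omega\cap\{|\rho|>\frac12\}$ and is $O(|1-\rho^2|^{1-A})$. By (C1) the coefficient is $O(\ell^{A-2})$, which is the second claim.

The same argument applies to $F^0$ alone, with $0$ in place of $\tm$, and gives $\int q^td\nu^0_\ell=O(1)$. If $(a',b')=(a,b)$ the measures are positive for large $\ell$, and the first claim follows. In general it follows from the Cauchy--Schwarz inequality, taking the same $N$ for all pairs.
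\end{proof}

Let $Q_{\ell,t}$ be the orthogonal projection onto the span of the collinear primaries with $J=\ell$ and $|\hb-t|<\frac14$. Set
\[
\Psi_{\ell,t}(a,b)=\ell^{\frac34-h_a-h_b}\,Q_{\ell,t}\,\psi(a,b)\in V,
\]
and define $\Psi^0_{\ell,t}(a,b)\in S^2V_+$ likewise. The following is our analogue of \cite[Lemma 3.1]{KMP}.

\begin{lemma}\label{lem:key}
The vectors $\Psi_{\ell,t}(a,b)$, $\Psi^0_{\ell,t}(a,b)$ are bounded as $\ell\to\infty$. If $t\in\hb_a+\hb_b+\Z$, then:
\begin{enumerate}
\item for $0<\sigma<\tm/2$, the component of $\Psi_{\ell,t}(a,b)$ with $|\hb-t|>\frac12\ell^{-\sigma}$ tends to $0$;
\item $\bigl(\Psi_{\ell,t}(a',b'),\Psi_{\ell,t}(a,b)\bigr)-\bigl(\Psi^0_{\ell,t}(a',b'),\Psi^0_{\ell,t}(a,b)\bigr)\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For bounded $\hb$ we have $w(\ell+\hb)\sim(4\pi)^{-1/2}\ell^{2N-1/2}$. So, up to a constant factor and an error $o(1)$, the scalar products in (2) are the masses of $(t-\frac14,t+\frac14)$ for $\nu_\ell$ and $\nu^0_\ell$. Boundedness follows from Proposition \ref{prop:laplace}.

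(1) Take $(a',b')=(a,b)$ and $2\sigma<B'<\tm$. Apply (C2) to $g_\ell(\zeta)=\int e^{\zeta t'}d(\nu_\ell-\nu_\ell^0)(t')$, and combine the values at $\zeta_0$ and $\zeta_0\pm2\pi i$. Since $\nu^0_\ell$ is supported in $t+\Z$, we get
\[
\int e^{\zeta_0t'}\sin^2\bigl(\pi(t'-t)\bigr)\,d\nu_\ell(t')=O(\ell^{-B'}).
\]
As $\nu_\ell$ is positive, the set $\frac12\ell^{-\sigma}<|t'-t|\le\frac12$ has mass $O(\ell^{2\sigma-B'})$.

(2) By Proposition \ref{prop:laplace} and the Weierstrass approximation theorem, $\int f\,d(\nu_\ell-\nu^0_\ell)\to0$ for every continuous $f$ with compact support. Take $f$ equal to $1$ on $|t'-t|\le\frac14$ and supported in $|t'-t|\le\frac12$. By the estimate just proved and the Cauchy--Schwarz inequality, the region $\frac14\le|t'-t|\le\frac12$ contributes $o(1)$.
\end{proof}

\section{Proof of Theorem \ref{T1}}
In this section $\ell$ tends to infinity in a fixed class modulo $\Z$. We call $\tau$ \emph{exceptional} if $\tau=d$ and there is a sequence of primaries, with spins tending to infinity in this class, whose twists are greater than $d-2$ and tend to $d-2$. For $\chi\in V$ put
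\[
\mathcal N_\ell(\chi)=\|\Lb_1\chi\|^2+\frac1\ell\sum_i\bigl(\|K_i\chi\|^2+\|E_i\chi\|^2\bigr).
\]

\begin{lemma}\label{lem:gap}
Let $\tau$ be non-exceptional, and fix finitely many irreducible $so(d-2)$-types. There is $\epsilon>0$ with the following property. If $\ell$ is large and $\chi$ is a collinear primary of these types, orthogonal to all top vectors, with $J_\chi=\ell$ and $|2\hb_\chi-\tau|<\epsilon$, then $\mathcal N_\ell(\chi)\ge\epsilon\|\chi\|^2$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such unit vectors $\chi$ with $\ell\to\infty$, $2\hb_\chi\to\tau$ and $\mathcal N_\ell(\chi)\to0$. Distinct summands of $V$ are orthogonal for $\mathcal N_\ell$, so we may assume that each $\chi$ lies in an irreducible module $M$. By Section \ref{sub:alg}, $M$ has bounded twist and spin $\ell+O(1)$, its top $T$ is of one of finitely many types, and the bidegree of $\chi$ relative to $T$ is bounded. Passing to a subsequence, we fix $T$ and this bidegree, which is not zero. We also assume that the twists of the $M$ converge to some $\tau'$, and that either all the $M$ are long or none is.

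The component of $M$ of a fixed relative bidegree has eventually constant dimension. On it $\Lb_k$ and $so(d-2)$ act with bounded norm, and $L_{\pm1},K_i,P_i,E_i,E_i^\dagger$ act with norm $O(\sqrt\ell)$. This follows from $\|X^\dagger\xi\|^2=\|X\xi\|^2+(\xi,[X,X^\dagger]\xi)$ and \eqref{rel}, by induction on the relative value of $h+2\hb$, which every raising operator increases. Choose orthonormal bases. Along a further subsequence the matrices of $\Lb_k$ and of
\[
A_0=L_1/\sqrt{2\ell},\qquad A_i=K_i/\sqrt\ell,\qquad B_i=E_i/\sqrt\ell
\]
converge in every bidegree, and so does $\chi$.

Modulo $L_0$, every element of $\g$ is $O(\sqrt\ell)$. Hence in the limit $A_0,A_i,B_i$ and their adjoints satisfy the canonical commutation relations of $2(d-2)+1$ independent oscillators. The limit space is thus the tensor product of their Fock space with the space $R$ of vectors killed by $A_0,A_i,B_i$.

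The $\Lb_k$ commute with $A_0$, and $(K_i,E_i^\dagger)$, $(E_i,P_i)$ are doublets for them. So they act on the oscillators as does the $sl_2$ spanned by
\[
\sum_{i\ge3} A_iB_i,\qquad\sum_{i\ge3} A_i^\dagger B_i^\dagger,\qquad \frac12\sum_{i\ge3}(A_i^\dagger A_i+B_i^\dagger B_i)+\frac{d-2}2 .
\]
Subtracting, we obtain a unitary action of $sl_2$ on $R$, whose Cartan element is $\Lb_0-\frac{d-2}2$. It has the eigenvalue $j=\frac12(\tau'-d+2)\ge0$ on $T$. The limit of $\chi$ is a lowest weight vector of $R$, of norm $1$, orthogonal to $T$.

We now compare graded dimensions, using (U2). If the $M$ are not long, then $R=T$, a contradiction. If they are long, then $R$ has the weights $j+k$, $k\in\Z_{\ge0}$, each with multiplicity $\dim T$. For $j>0$ the space $T$ generates $R$, again a contradiction. For $j=0$ the vectors of weight $1$ generate $T^\perp$, so the limit of $\chi$ has weight $1$. Then $\tau=d$ and $\tau'=d-2$, and $\tau$ is exceptional.
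\end{proof}

We can now compare the primaries of $V$ with those of generalized free fields.

\begin{theorem}\label{thm:main}
Let $W\subset V_+$ be a finite sum of primaries, let $\tau$ be non-exceptional, and let $0<\sigma<\tm/2$. Let $\mathcal T_\ell$ be the space of top vectors of $S^2W$ of spin $\ell$ and twist $\tau$. For large $\ell$ there is an injective $so(d-2)$-equivariant map $\iota_\ell$ from $\mathcal T_\ell$ to the span of the top vectors of $V$ of spin $\ell$ and twist within $\ell^{-\sigma}$ of $\tau$. Uniformly for unit vectors $p\in\mathcal T_\ell$, one has $\|\iota_\ell p\|\to1$ and
\begin{equation}\label{ope}
\bigl(\iota_\ell p,\psi(a,b)\bigr)=\bigl(p,\psi^0(a,b)\bigr)+o\bigl(\ell^{\,h_a+h_b-\frac34}\bigr)
\end{equation}
for any fixed collinear primaries $a,b\in W$.
\end{theorem}
\begin{proof}
Let $\mathcal F_{\ell,t}$ be the space of collinear primaries of $S^2W$ with $J=\ell$ and $\hb=t$. Choose an orthonormal basis of collinear primaries of $W$. Finitely many pairs $a,b$ from it satisfy $\hb_a+\hb_b=t$. For such a pair, the tensor product of the two modules over $L_0,L_{\pm1}$ has one collinear primary at each level $k\ge0$. The projection of $e^{L_{-1}}a\otimes e^{-L_{-1}}b$ to it has squared norm
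\[
\frac{4^k(2h_a)_k(2h_b)_k}{k!\,(2h_a+2h_b+k-1)_k}\sim C\,k^{2h_a+2h_b-\frac32},\qquad C>0 .
\]
Take $k=\ell-J_a-J_b$. It follows that, for large $\ell$, the vectors $\Psi^0_{\ell,t}(a,b)$ attached to the unordered pairs form an orthogonal basis of $\mathcal F_{\ell,t}$, with norms bounded above and below. Here we omit the pairs with $k\notin\Z$, and those with $a=b$ and $\ell$ odd; for these both $\Psi^0_{\ell,t}$ and $\Psi_{\ell,t}$ vanish. By \eqref{exch} the rule
\[
\Phi\,\Psi^0_{\ell,t}(a,b)=\Psi_{\ell,t}(a,b)\qquad(\hb_a+\hb_b=t)
\]
defines a linear map $\Phi:\mathcal F_{\ell,t}\to V$. It is $so(d-2)$-equivariant, and $\Phi^\dagger\Phi=1+o(1)$ by Lemma \ref{lem:key}(2).

Let $X$ be one of $\Lb_1,E_i,P_i$, and let $(e,\bar e)$ be its bidegree. We claim that $\ell^{-e}\pi X$ is bounded on $\mathcal F_{\ell,t}$, and that
\begin{equation}\label{inter}
\ell^{-e}\,\pi X\,\Phi=\ell^{-e}\,\Phi\,\pi X+o(1).
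\end{equation}
Since $X$ commutes with $L_{-1}$, we have $\pi X\pi=\pi X$, and \eqref{cov} reads
\[
X\psi(a,b)=\psi(e^{-\Lb_{-1}}Xe^{\Lb_{-1}}a,\,b)+\psi(a,\,e^{\Lb_{-1}}Xe^{-\Lb_{-1}}b).
\]
The first term is a finite sum of terms $\psi(L_{-1}^ja_1,b)$, where $a_1\in W$ is a collinear primary with $h_{a_1}+j=h_a+e$ and $\hb_{a_1}\in\hb_a+\bar e+\Z_{\ge0}$. By \eqref{der}, such a term contributes
\[
2^{-j}\,\Psi_{\ell+e-\bar e,\,t+\bar e}(a_1,b)+o(1)
\]
to $\ell^{-e}\pi X\Psi_{\ell,t}(a,b)$. If $\hb_{a_1}>\hb_a+\bar e$, the corresponding vector $\Psi^0$ is zero, so this contribution tends to $0$ by Lemma \ref{lem:key}(2). The second term is treated in the same way. The same computation, with the same coefficients, holds for $\psi^0$. This proves the claim.

Now let $t=\tau/2$, let $p\in\mathcal T_\ell$ be a unit vector, and put $\chi=\Phi p$. Then $\|\chi\|\to1$, and \eqref{inter} gives
\begin{equation}\label{small}
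\Lb_1\chi=o(1),\qquad \|\pi E_i\chi\|^2=o(\ell),\qquad\|\pi P_i\chi\|^2=\|\pi P_ip\|^2+o(\ell)=O(\ell).
\end{equation}
For $X=E_i,P_i$ we have $L_1^2X\chi=0$, and $L_0=\ell+O(1)$ on $X\chi$. Hence
\[
\|X\chi\|^2=\|\pi X\chi\|^2+O(\ell^{-1})\,\|[L_1,X]\chi\|^2 .
\]
Put $u=\|K_i\chi\|^2$ and $v=\|E_i\chi\|^2$. By \eqref{rel} these two relations become
\[
v=\|\pi E_i\chi\|^2+O(u/\ell),\qquad u+\ell\|\chi\|^2=\|\pi P_i\chi\|^2+O(1+v/\ell).
\]
They also hold for $p$, for which $u=v=0$; so $\|\pi P_ip\|^2=\ell+O(1)$. With \eqref{small} they now give $u,v=o(\ell)$. Thus $\mathcal N_\ell(\chi)\to0$.

Let $\iota_\ell p$ be the projection of $\chi$ onto the top vectors with $|2\hb-\tau|\le\ell^{-\sigma}$. By Lemma \ref{lem:key}(1), the component of $\chi$ outside this range of $\hb$ tends to $0$. The form $\mathcal N_\ell$ is diagonal with respect to $\Lb_0$ and vanishes on top vectors, and finitely many $so(d-2)$-types occur in the spaces $\mathcal F_{\ell,t}$. So Lemma \ref{lem:gap} gives $\chi-\iota_\ell p\to0$, uniformly in $p$. In particular $\iota_\ell$ is injective for large $\ell$. Finally, \eqref{ope} follows from Lemma \ref{lem:key}(2), on expanding $p$ in the above basis.
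\end{proof}

It remains to see that $\mathcal T_\ell\ne0$ in the situation of Theorem \ref{T1}. This is well known for scalars. We include an argument which covers all unitary modules.

\begin{proposition}\label{prop:count}
Let $O_1,O_2$ and $\tau=\tau_1+\tau_2+2n$ be as in Theorem \ref{T1}, with $\tau=d$ allowed. For all large $\ell$ as there, $O_1\otimes O_2$ (resp.\ $S^2O_1$, if $O_1=O_2$) has a non-zero top vector of spin $\ell$ and twist $\tau$.
\end{proposition}
\begin{proof}
If $n=0$, take the collinear primary of spin $\ell$ built from top vectors of $O_1$ and $O_2$. It has the least possible value of $\hb$, so it is a top vector. We may therefore assume that $O_1,O_2$ are not free.

Let $Z_j(q)=\sum q^{\hb_a}$, the sum over a basis of collinear primaries of $O_j$. This is the character of $O_j/(L_{-1}-1)O_j$. On this space $[E_i,P_{i'}]=\delta_{ii'}$, by \eqref{rel}. As in Lemma \ref{lem:gap}, it is therefore the tensor product of a Fock space of $d-2$ oscillators and an $sl_2$-module, whose weights are at least $\frac{\tau_j}2-\frac{d-2}4>0$. All composition factors of the latter are Verma modules. Hence
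\[
r_j(q)=(1-q)(1-q^{1/2})^{d-2}Z_j(q)
\]
has non-negative coefficients, and its lowest power is $q^{\tau_j/2}$.

We work up to a fixed order in $q$ and for large $\ell$. By the proof of Theorem \ref{thm:main}, the collinear primaries with $J=\ell$ have the character $Z_1Z_2$ in $O_1\otimes O_2$, and $\frac12(Z_1(q)^2+(-1)^\ell Z_1(q^2))$ in $S^2O_1$. They lie in long modules, because $\tau_1+\tau_2>d-2$. If a variable $y$ records $J$, the character of the top of a long module is that of its collinear primaries multiplied by
\[
(1-q/y)(1-q^{1/2})^{d-2}(1-q^{1/2}/y)^{d-2}.
\]
On a sequence which is constant (resp.\ alternating) in $\ell$ this factor acts by its value at $y=1$ (resp.\ $y=-1$). So the top vectors of spin $\ell$ have the character
\[
\frac{r_1(q)r_2(q)}{1-q},\qquad\text{resp.}\qquad \frac{r_1(q)^2+(-1)^\ell r_1(q^2)}{2(1-q)} .
\]
In the first case, and in the second for even $\ell$, the coefficient of $q^{\tau/2}$ is positive.
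\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Theorem \ref{thm:main} to $W=O_1+O_2$ and to the vector $p$ given by Proposition \ref{prop:count}. By construction $\iota_\ell p$ is a combination of projections of vectors $\psi(a,b)$ with $a\in O_1$, $b\in O_2$. So any primary in which it has a non-zero component occurs in the operator product of $O_1$ and $O_2$.
\end{proof}

\begin{corollary}
The closure $\mathcal S$ of the set of twists of the primaries satisfies $\mathcal S+\mathcal S\subseteq\mathcal S\cup\{d\}$.
\end{corollary}

\section{Multi-twist operators}
\begin{proof}[Proof of Theorem \ref{T2}]
Put $S_j=\tau_1+\dots+\tau_j$. We claim that for $j\ge2$ and every $\epsilon'>0$ there are infinitely many primaries with spin in $\ell_1+\dots+\ell_j+\Z$ and twist within $\epsilon'$ of $S_j$ or, if $S_j=d$, within $\epsilon'$ of $d$ or of $d-2$. For small $\epsilon'$ these primaries are not free.

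We argue by induction. Let $O$ be such a primary for the index $j-1$ and the tolerance $\epsilon'/2$; for $j=2$ let $O=O_1$. Let $\tau'$ be the twist of $O$, increased by $2$ if it is close to $S_{j-1}-2$. Then $\tau'+\tau_j$ is within $\epsilon'/2$ of $S_j$. If it is not exceptional, the claim follows from Theorem \ref{thm:main} and Proposition \ref{prop:count}, applied to $O$ and $O_j$. If it is exceptional and $\epsilon'$ is small, then $S_j=d$, and the claim holds by the definition of an exceptional value.

Now fix $m$. Choose $m$ distinct primaries $O^{(1)},\dots,O^{(m)}$, different from $O_k$, as in the claim for $j=k-1$ and $\epsilon'<\min(\epsilon,|\tau-d|)$. By Proposition \ref{prop:count}, used with $n$ or $n+1$, each $O^{(i)}\otimes O_k$ has top vectors of every large spin $\ell\in\ell_1+\dots+\ell_k+\Z$ with a fixed twist $\tau^{(i)}\ne d$, where $|\tau^{(i)}-\tau|<\epsilon$.

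Apply Theorem \ref{thm:main} to $W=O_k+\sum_iO^{(i)}$ and to each of the values $\tau^{(i)}$. For large $\ell$, distinct values give disjoint ranges of twists. Hence a direct sum of $m$ non-zero $so(d-2)$-modules embeds in the space of top vectors of $V$ of spin $\ell$ and twist in $(\tau-\epsilon,\tau+\epsilon)$. The top of a primary is irreducible, so there are at least $m$ such primaries.
\end{proof}

\section{The first correction}\label{sec:corr}
Let $\phi$ be as in Theorem \ref{T3}. The coefficients there are $\lambda_i=(c_i,\phi(1)\phi(0)\one)$, where $c_i$ is a unit top vector of the corresponding primary. The \emph{mean twist of the leading double-twist family} is
\[
\frac{(\Psi,2\Lb_0\Psi)}{(\Psi,\Psi)},\qquad\Psi=\Psi_{\ell,\Delta}(\phi,\phi).
\]
In other words, it is the mean of $2\hb_c$ over the collinear primaries with $J_c=\ell$ and $|2\hb_c-2\Delta|<\frac12$, with the weights $|\psi_c|^2$.

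\begin{proof}[Proof of Theorem \ref{T3}]
We repeat Section \ref{sec:key} with all four vectors equal to $\phi$, keeping one more term. By Lemma \ref{lem:key}, infinitely many primaries in $\phi\times\phi$ have twist at most $2\Delta+o(1)$. Hence $p=\Delta-\tau_*/2$ is positive. Below, $\eta'$ denotes small positive constants.

Put $z=4\rho/(1+\rho)^2$ and $y=(1-z)/z=(1-\rho)^2/4\rho$, and define $\bar z,\bar y$ likewise. Then $F=2^{-4\Delta}G(z,\bar z)$, where $G$ is the reduced four-point function, and \eqref{crossing} reads $G(z,\bar z)=(y\bar y)^{-\Delta}G(1-z,1-\bar z)$. Separating the terms with $h=0$ and $h=\tau_*/2$ in the crossed channel, we obtain near $\rho=1$
\[
F-F^0=2^{-4\Delta}\,\bar y^{-\Delta}H(\rb)\,y^{-p}+O(|y|^{-p+\eta'}),\qquad H=\sum_i|\lambda_i|^2\,k_{\tau_*/2+\ell_i}(1-\bar z),
\]
where $k_h(z)=z^h\,{}_2F_1(h,h;2h;z)$. The sum is finite, so $H(q)=H_1(q)\log q+H_2(q)$ with $H_1,H_2$ holomorphic for $|q|<1$, and $H_1(0)=-\Lambda$.

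Here $\alpha=\beta=0$. A direct computation, using \eqref{sq}, gives
\[
\Cas y^{-p}=p^2y^{-p-1}+p(p-1)y^{-p},\qquad
\Ab y^{-p'}=\frac{\Gamma(p'-\frac12)}{2\sqrt\pi\,\Gamma(p')}(4\rho)^{p'}(1-\rho)^{1-2p'}\quad(p'>\tfrac12).
\]
With $p'=p+N$ this determines the leading singularity at $\rho=1$ of the function $I$ in the proof of Proposition \ref{prop:laplace}. By Lemma \ref{lem:abel}(1) the remainder is smaller by a positive power of $|1-\rho|$. The function $I$ is even. So (C1) and the duplication formula give, for even $\ell$,
\begin{equation}\label{second}
\int q^t\,d(\nu_\ell-\nu^0_\ell)=\frac{M(q)H(q)}{\Gamma(p)^2}\,\ell^{-\tau_*}+O(\ell^{-\tau_*-\eta'}),\qquad
\int q^t\,d\nu^0_\ell\to\frac{M(q)}{\Gamma(\Delta)^2},
\end{equation}
where $M(q)=m_0\,q^\Delta(1-q)^{-2\Delta}$ and $m_0=4^{1-\Delta}$. In particular the $\nu_\ell$-mass of the interval $U=(\Delta-\frac14,\Delta+\frac14)$ tends to $m_0/\Gamma(\Delta)^2$.

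By (C2) there is $\zeta_0$ such that the error in the first formula of \eqref{second} is $o(\ell^{-\tau_*})$, uniformly for $\log q\in\zeta_0+i[-2\pi,2\pi]$. Write $M(q)H(q)=\sum_{j\ge0}q^{\Delta+j}(a_j\log q+b_j)$, so that $a_0=-m_0\Lambda$. If $f(t)=\int e^{\zeta t}d\mu(\zeta)$ for a finite measure $\mu$ on this segment, then
\[
\int f\,d(\nu_\ell-\nu_\ell^0)=\frac{\ell^{-\tau_*}}{\Gamma(p)^2}\sum_{j\ge0}\bigl(a_jf'(\Delta+j)+b_jf(\Delta+j)\bigr)+o(\ell^{-\tau_*}).
\]
This applies to
\[
f_1(t)=e^{\zeta_0(t-\Delta)}\sin^2\bigl(\pi(t-\Delta)\bigr),\qquad f_2(t)=\frac{f_1(t)}{\pi^2(t-\Delta)} .
\]
Both vanish on $\Delta+\Z$, which supports $\nu_\ell^0$. So do their derivatives, except that $f_2'(\Delta)=1$. Hence
\begin{equation}\label{moments}
\int f_1\,d\nu_\ell=o(\ell^{-\tau_*}),\qquad\int f_2\,d\nu_\ell=-\frac{m_0\Lambda}{\Gamma(p)^2}\,\ell^{-\tau_*}+o(\ell^{-\tau_*}).
\end{equation}
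The function equal to $t-\Delta$ on $U$ and to $0$ elsewhere differs from $f_2$ by at most a constant times $f_1$. Since $\nu_\ell\ge0$, the second formula in \eqref{moments} also gives $\int_U(t-\Delta)\,d\nu_\ell$. For the same reason we may remove the weight $w(\ell+t)/w(\ell+\Delta)=1+O(|t-\Delta|/\ell)$. Dividing by the mass of $U$ and multiplying by $2$ proves the theorem.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{T3}, the dimensions of the primaries in $\phi\times\phi$ lie in infinitely many classes modulo $\Z$.
\end{corollary}
\begin{proof}
Otherwise $\Delta$ is isolated among the eigenvalues of $\Lb_0$ which occur. Then $|f_2|\le Cf_1$ on the supports of all the $\nu_\ell$. This contradicts \eqref{moments}, since $\Lambda>0$.
\end{proof}

\begin{remark}
We point out what our arguments leave open.

(1) We do not know whether an exceptional value ever occurs. It appears in Lemma \ref{lem:gap} because the normalized divergence of an almost conserved current is almost a top vector of twist $d$.

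(2) For an individual primary we obtain any exponent $\sigma<\tm/2$, while Theorem \ref{T3} gives the exponent $\tau_*$ for a mean. We do not know whether the former can be improved in general.

(3) The Fock space picture of large spin (see \cite{FKPS}, \cite{KM}) predicts that the number of primaries in Theorem \ref{T2} grows at least like $\ell^{k-2}$. Our proof adds one constituent at a time, with constants depending on the previous ones, and gives no rate of growth.
\end{remark}

\end{document}
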